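\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lb}{\underline L}
\newcommand{\thb}{\underline\theta}
\newcommand{\us}{\underline s}
\newcommand{\uh}{\underline h}
\newcommand{\ub}{\underline b}
\newcommand{\ug}{\underline\gamma}
\newcommand{\hg}{\hat\gamma}
\newcommand{\cN}{\mathcal N}
\newcommand{\uN}{\underline{\mathcal N}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
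\newcommand{\Mext}{M_{\mathrm{ext}}}

\title{Formation of Black Rings for the Einstein Vacuum Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Emparan--Reall black ring forms in finite advanced time from smooth, asymptotically flat vacuum data on $\R^4$. The data contain no closed trapped or marginally trapped surface, in either time direction. At late times the exterior and the event horizon of their development are exactly those of the prescribed ring. More generally, every regular non-degenerate stationary vacuum black hole in five dimensions whose horizon components are $S^3$ or $S^1\times S^2$ forms from data without trapping. In higher dimensions the same holds under an isotopy condition on metrics of positive scalar curvature. The proof is a non-perturbative characteristic gluing to all orders. It uses shear pulses whose effect can be computed exactly, a deformation of the horizon that keeps the incoming expansion negative, and a fixed point theorem that matches all transversal derivatives at once.
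\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a time-oriented Lorentzian manifold of dimension $n+1\geq5$. We consider the Einstein vacuum equations
\begin{equation}\label{EQ:EVE}
\Ric(g)=0 .
\end{equation}
For $n=4$, Emparan and Reall \cite{ER} found a two-parameter family of stationary, asymptotically flat solutions whose event horizons have cross-section $S^1\times S^2$. These are the black rings. Their maximal analytic extension is eternal and contains a white hole. The explicit solution therefore leaves open whether such a black hole can be produced by evolution.

In this paper we show that it can. Every black ring, thin or fat, is the exact end state of a smooth vacuum spacetime which starts without trapped surfaces. The argument does not use the explicit form of the ring, and it applies to stationary black holes with other topologies and with several components.

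\subsection{Background and the Black Ring Problem}

In $3+1$ dimensions, Christodoulou \cite{Chr} proved that gravitational waves can create trapped spheres. Li and Yu \cite{LY} and Li and Mei \cite{LM} obtained complete Cauchy data, free of trapped surfaces, with this behavior. Kehle and Unger \cite{KU1,KU2} introduced the method of prescribing the final black hole exactly, by characteristic gluing along its event horizon. In vacuum they formed very slowly rotating Kerr black holes. Czimek \cite{Cz} has recently formed extremal Kerr. In five dimensions, Crump, Gadioux, Reall and Santos \cite{CGRS} formed extremal Myers--Perry black holes numerically. The horizons in all these works are spheres.

Ring-shaped apparent horizons have been found numerically in the presence of singular matter sources \cite{IN,YN,YS}. To our knowledge, no solution of \eqref{EQ:EVE} was known which starts without trapping and settles down to a stationary black hole with a non-spherical horizon.

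There are three obstacles. A ring of given mass has a minimal angular momentum, so there is no slowly rotating regime. Axisymmetric vacuum evolution conserves angular momentum, so the rotational symmetry has to be broken. Finally, the algebraic structure of Kerr, which is used in \cite{Cz} to invert the linearized gluing problem, is not available.

\subsection{Geometric Setting and Main Result}

Let $W$ be a compact domain with smooth boundary in a spacelike hypersurface $\Sigma$. Then $\partial W$ has an outgoing and an incoming future null expansion. We call $\Sigma$ \emph{free of trapping} if, for every such $W$, the outgoing expansion is positive at some point of $\partial W$ and the incoming expansion is negative at some point of $\partial W$. On $\Sigma\cong\R^n$ this excludes all closed embedded trapped surfaces, all marginally outer trapped surfaces, and their time reverses.

\begin{theorem}[Main result; cf.\ Theorem \ref{TH:Main}]\label{TH:Intro}
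Let $(M_*,g_*)$ be any Emparan--Reall black ring, and let $\epsilon>0$. There is a smooth, complete, asymptotically flat vacuum data set on $\Sigma\cong\R^4$ whose maximal globally hyperbolic development $(M,g)$ has the following properties.
\begin{itemize}
\item \textup{(No initial trapping.)} $\Sigma$ is free of trapping. The event horizon meets $\Sigma$ in a surface of area less than $\epsilon$.
\item \textup{(Formation.)} The future of $\Sigma$ contains a closed trapped surface diffeomorphic to $S^1\times S^2$.
\item \textup{(Final state.)} There is a Cauchy hypersurface $\Sigma'\subset J^+(\Sigma)$, equal to $\Sigma$ outside a compact set, to the future of which the exterior and the event horizon of $M$ are isometric to those of $M_*$.
\end{itemize}
\end{theorem}

The notion of formation is that of \cite{LY}. In \cite{KU2,Cz} the data have finite regularity, but the initial hypersurface misses the black hole region altogether. We do not prove this last property. Our $\Sigma$ meets the black hole region in a thin solid torus, which lies in Minkowski space apart from a boundary collar. We also make no claim about degenerate horizons or about stability. Numerical work indicates that rings are unstable \cite{FKT}.

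\subsection{Physical Heuristics}

This subsection is not used in the proofs. The light front emitted by a circle in five-dimensional Minkowski space has, at early times, cross-sections $S^1\times S^2$ which expand and have positive scalar curvature. We send gravitational waves across this front until it becomes the horizon of a ring.

The waves change the metric $\gamma$ of the cross-sections, and also a one-form $\omega$ which is the density of angular momentum. If the change is slow compared with the surface gravity, it costs little area. The front should also never become the boundary of a white hole. This is ensured by the inequality
\begin{equation}\label{EQ:Q}
Q(\gamma,\omega):=\tfrac12R_\gamma-\dv_\gamma\omega-|\omega|_\gamma^2>0 ,
\end{equation}
where $R_\gamma$ is the scalar curvature. One thus expects to reach every horizon which is joined to the light front by a path of pairs satisfying \eqref{EQ:Q}.

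\subsection{New Ingredients}

\subsubsection{Exact control of the angular momentum density}
Quadratic effects of shear were used by Czimek and Rodnianski \cite{CR} to change conserved charges, and rotating pulses were used in \cite{Cz} to reach the spin of extremal Kerr. We find linearly polarized pulses which change $\omega$ by exactly $a^2d\varphi$, for any functions $a$ and $\varphi$. They exist on every closed manifold of dimension at least three. A superposition produces any small one-form without error.

\subsubsection{Deformation through positive data}
An argument in the manner of the Chow--Rashevskii theorem then shows that shear alone connects any two points in a component of the set \eqref{EQ:Q} with the same volume form. This is a null counterpart of the collars of Mantoulidis and Schoen \cite{MS}, which also follow volume-preserving paths of metrics. As in \cite{Cz}, the Raychaudhuri equation is solved backwards from the horizon and the final cross-section is an unknown.

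\subsubsection{Matching all transversal derivatives}
Following the bifurcate gluing of Aretakis, Czimek and Rodnianski \cite{ACR}, we use two null hypersurfaces. The Taylor series of the free data on each must agree with the transversal derivatives transported along the other. This is a circular condition, and the number of angular derivatives it loses is unbounded. We solve it with a smoothing version of Borel's lemma and the Schauder--Tychonoff theorem. The linearized Einstein equations at the final black hole are never inverted.

\subsection{Other Related Results}

Chru\'sciel, Cong and Gray \cite{CCG} proved characteristic gluing to any finite order in higher dimensions, near Birmingham--Kottler metrics. Galloway and Schoen \cite{GS} showed that stable horizons carry positive scalar curvature, apart from a borderline case. Marques \cite{Mar} proved the connectedness theorem which removes our isotopy hypothesis in five dimensions. The barriers in Section \ref{S:Prelim} are a form of the classical argument that trapped surfaces cannot be seen from infinity; see \cite{CGS}.

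\subsection{Organization of the Paper}

Section \ref{S:Settings} records the equations and the class of black holes. Section \ref{S:Main} states the general theorem and the gluing theorem. Section \ref{S:Prelim} treats barriers, the set \eqref{EQ:Q} and the pulses. Section \ref{S:Fixed} proves the fixed point lemma, and Section \ref{S:Gluing} proves the gluing theorem. Section \ref{S:Formation} constructs the Cauchy data.

\subsection{Notations}

All objects are smooth. We put $m=n-1\geq3$, and $N$ is a closed connected $m$-manifold. On $I\times N$ the symbols $d$, $\dv$ and $\Delta$ act along $N$. The spacetime connection is $D$. If $X$ is a $\gamma$-symmetric endomorphism, then $\gamma e^{X}$ is the metric $\gamma(e^X\cdot,\cdot)$. An \emph{optical function} is a function $w$ such that $-\nabla w$ is future-directed and null. The expansion of its level sets along $-\nabla w$ is $\theta_w=-\Box_gw$.

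\section{Settings}\label{S:Settings}

\subsection{Geometric Quantities and Equations}

Let $I\times N$ be a null hypersurface with future-directed generator $L=\partial_s$. Let $\Lb$ be the other null normal of the sections, with $g(L,\Lb)=-1$. We write $\gamma$ for the induced metric and $\chi=\frac12\partial_s\gamma$. The trace and the trace-free part of $\gamma^{-1}\chi$ are $\theta$ and $\sigma$, and $\thb$ is the expansion along $\Lb$. Finally,
\[
D_LL=\kappa L,\qquad \omega(X)=-g(D_XL,\Lb).
\]
On a given section, replacing $L$ by $aL$ replaces $\omega$ by $\omega+d\log a$. Exchanging $L$ and $\Lb$ replaces $\omega$ by $-\omega$. In vacuum the standard null structure equations hold:
\begin{subequations}
\begin{align}
\partial_s\theta&=\kappa\theta-\tfrac1m\theta^2-|\sigma|^2,\label{EQ:Ray}\\
\partial_s\omega+\theta\omega&=d\kappa+\tfrac{m-1}m\,d\theta-\dv_\gamma\sigma,\label{EQ:Dam}\\
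\partial_s\thb+(\kappa+\theta)\thb&=-Q(\gamma,\omega).\label{EQ:Cross}
\end{align}
\end{subequations}
A \emph{null data set} is a triple $(\gamma,\kappa,\omega)$ on $I\times N$ satisfying \eqref{EQ:Ray} and \eqref{EQ:Dam}.

Write $\gamma=r^2\hg$, where the volume form of $\hg$ does not depend on $s$, and put $\mu=r^m$. Then $\sigma=\frac12\hg^{-1}\partial_s\hg$ and $\theta=\partial_s\mu/\mu$. Equations \eqref{EQ:Ray} and \eqref{EQ:Dam} become
\begin{gather}
m(\partial_s^2r-\kappa\,\partial_sr)+|\sigma|^2r=0,\label{EQ:r}\\
\partial_s(\mu\omega)=\mu\big(d\kappa+\tfrac{m-1}m\,d\theta\big)-\dv_{\hg}(\mu\sigma).\label{EQ:mom}
\end{gather}
Where $\theta>0$, we may instead prescribe $\gamma$ freely and define $\kappa$ by \eqref{EQ:Ray}. Substituting this $\kappa$ in \eqref{EQ:mom} gives
\begin{equation}\label{EQ:p}
\partial_sp=\mu\,d\big(|\sigma|^2/\theta\big)-\dv_{\hg}(\mu\sigma),\qquad p:=\mu(\omega-d\log\theta).
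\end{equation}

Let $y$ be the affine parameter of the geodesics tangent to $\Lb$. In the resulting Gaussian null coordinates,
\[
g=-2\,ds\,dy+F\,ds^2+2Y_A\,dx^Ads+G_{AB}\,dx^Adx^B .
\]
At $y=0$ we have $F=Y=0$, $\partial_yF=2\kappa$ and $\partial_yY=2\omega$. The \emph{past side} of the hypersurface is $\{y<0\}$. Its \emph{transversal derivatives} are $b_j=\partial_y^jG|_{y=0}$, so that $\thb=\frac12\tr_\gamma b_1$.

\begin{lemma}[Transport of transversal derivatives]\label{LE:Transport}
In vacuum,
\begin{equation}\label{EQ:b}
\partial_sb_j=A_jb_j+P_j,\qquad j\geq1 .
\end{equation}
In local coordinates, $A_j$ and $P_j$ are universal polynomials in $\gamma^{-1}$, in $\gamma,\chi,\kappa,\omega,b_1,\dots,b_{j-1}$, and in the angular derivatives of these. They have total degree at most one in $\chi$ and its derivatives. The trace of \eqref{EQ:b} for $j=1$ is \eqref{EQ:Cross}. The null data and the $b_j$ determine the whole Taylor series of $g$ at $y=0$.
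\end{lemma}

\begin{proof}
We use the Ricci tensor in Gaussian null coordinates, listed in \cite[Appendix A]{HIW}. The component $\Ric_{yA}$ contains no $s$-derivative. In $\Ric_{sy}$ and $\Ric_{AB}$, the terms with an $s$-derivative are contractions of $\partial_s\partial_yG$ and $\partial_sG\,\partial_yG$, and they contain neither $F$ nor $Y$. In all three components, $\partial_y^2G$ occurs only with an undifferentiated factor $F$ or $Y$.

Now argue by induction on $j$, evaluating at $y=0$. For $j\geq2$, the equation $\partial_y^{j-2}\Ric_{yA}=0$ gives $\partial_y^jY$, and then $\partial_y^{j-2}\Ric_{sy}=0$ gives $\partial_y^jF$. These involve $b_i$ and $\partial_sb_i$ only for $i<j$. For $j\geq1$, the equation $\partial_y^{j-1}\Ric_{AB}=0$ gives $\partial_sb_j$ and is linear in $b_j$. After substitution, each term contains at most one factor $\chi$ or $\partial_sb_i$ with $i<j$. We eliminate the latter by the earlier equations.
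\end{proof}

\subsection{The Characteristic Initial Value Problem}

The next result is due to Rendall \cite{Ren} near the corner and to Luk \cite{Luk} in four dimensions. For higher dimensions see \cite[Theorem A.1]{RS} and \cite[Theorem 1.1]{CTG}.

\begin{theorem}[Neighborhood theorem]\label{TH:CIVP}
Consider two null data sets on half-open intervals times $N$. Suppose that at their initial sections the metrics agree and the one-forms are opposite. Then there is a vacuum metric, smooth up to the boundary, on a future neighborhood of two null hypersurfaces issuing from a common corner, which induces these data. The two generators have inner product $-1$ at the corner. Near the corner the solution is unique up to isometry. The time-reversed statement also holds.
\end{theorem}

\subsection{Stationary Black Holes}\label{SS:BH}

A \emph{non-degenerate Killing horizon} will mean a null hypersurface $\cH\cong(0,\infty)\times N$ with affine parameter $V\in(0,\infty)$, such that $V\partial_V$ is the restriction of a Killing field. Here $\chi=0$. Hence, for $L=\partial_V$, all cross-sections carry the same pair $(\gamma_*,\omega_*)$.

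For $f>0$ on $N$, consider the foliation $V=fe^s$. It has $\kappa=1$ and $\omega=\omega_*+d\log f$, and $\partial_s\thb=0$ by symmetry. We apply \eqref{EQ:Cross} and return to the normalization $L=\partial_V$. On the section $\{V=f\}$ this gives
\begin{equation}\label{EQ:L}
\thb=-\cL f,\qquad \cL f:=fQ(\gamma_*,\omega_*+d\log f)=-\Delta f-2\omega_*(\nabla f)+Q(\gamma_*,\omega_*)f .
\end{equation}
The operator $\cL$ and its adjoint have a common real principal eigenvalue $\lambda$, with positive eigenfunctions \cite[Section 4]{AMS}. We always divide $V$ by the eigenfunction of $\cL$, so that $Q(\gamma_*,\omega_*)=\lambda$. The horizon is \emph{strictly stable} if $\lambda>0$.

\begin{definition}[Regular black holes]\label{DE:BH}
A \emph{regular black hole} is a globally hyperbolic vacuum spacetime $(M_*,g_*)$ with a one-parameter group of isometries $\phi_t$ such that the following hold.
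\begin{enumerate}
\item $M_*$ contains a closed region $\Mext=\{t\in\R,\ |x|\geq R_0\}$ on which $\phi_t$ translates $t$. There $g_*$ differs from the Minkowski metric by $O(|x|^{-a})$, with first derivatives $O(|x|^{-a-1})$, for some $a>0$.
\item The event horizon $\cH=\partial I^-(\Mext)\cap I^+(\Mext)$ is a finite disjoint union of non-degenerate Killing horizons.
\item Let $\cE=I^+(\Mext)\cap I^-(\Mext)$ be the exterior. Some spacelike Cauchy hypersurface meets $I^-(\Mext)\cup\cH$ in a hypersurface $\Sigma_*\subset\cE\cup\cH$ whose boundary is a cross-section of $\cH$, and which is the union of a compact set and $\{t=0,\ |x|\geq R_0\}$.
\end{enumerate}
\end{definition}

We enlarge $R_0$ so that $\partial_t$ and $\nabla t$ are timelike on $\Mext$, and all coordinate spheres there have $\theta>0>\thb$.

Every Emparan--Reall ring is a regular black hole. Indeed, Chru\'sciel and Cortier \cite[Sections 3 and 4]{CC} construct an extension with a bifurcate Killing horizon. They prove that this horizon bounds the exterior, and that $\{t=0\}$ extends through the bifurcation surface to a Cauchy hypersurface. We push this hypersurface slightly to the future near the bifurcation surface. The resulting $\Sigma_*$ is diffeomorphic to $\R^4$ minus an open tube around a circle.

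\section{Initial Data and Main Theorem}\label{S:Main}

\subsection{Seeds}

Let $\cP$ be the set of pairs $(\gamma,\omega)$ on $N$ with $Q(\gamma,\omega)>0$. It is open in the $C^\infty$ topology, and it is invariant under diffeomorphisms and constant rescalings of $\gamma$. For fixed $\gamma$ it is convex in $\omega$, because $Q$ is concave in $\omega$.

\begin{definition}[Seeds]
A \emph{seed} is a closed connected spacelike submanifold $S$ of codimension two in a vacuum spacetime, with null normals $L$ and $\Lb$, such that
\[
\theta>0>\thb,\qquad R_\gamma>0,\qquad (\gamma^0,\omega^0):=(\gamma,\ \omega-d\log\theta)\in\cP .
\]
\end{definition}

The pair $(\gamma^0,\omega^0)$ does not depend on the normalization of $L$. Let $C\subset\R^n$ be a closed submanifold whose components have codimension at least three. Let $\Omega_\rho$ be its closed tubular neighborhood of radius $\rho$, placed in the hyperplane $\{x^0=0\}$ of Minkowski space.

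\begin{lemma}[Thin tubes]\label{LE:Tube}
For small $\rho$, each component of $\partial\Omega_\rho$ is a seed. Its area tends to zero with $\rho$.
\end{lemma}

\begin{proof}
Let $H$ be the mean curvature, and take for $L$ the sum of $\partial_0$ and the outer unit normal. Then $\theta=H$, $\thb=-H/2$ and $\omega=0$, so $Q(\gamma^0,\omega^0)=\frac12R_\gamma-H\Delta(1/H)$. Consider a component of $C$ of codimension $q$. After dilation by $1/\rho$, the boundary converges smoothly and locally to $\R^{n-q}\times S^{q-1}$, uniformly in the base point. Therefore $\rho H\to q-1$, $\rho^2R_\gamma\to(q-1)(q-2)>0$ and $\rho^2H\Delta(1/H)\to0$. The area is $O(\rho^{q-1})$.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Black hole formation]\label{TH:Main}
Let $(M_*,g_*)$ be a regular black hole of dimension $n+1\geq5$. Suppose there are $C\subset\R^n$ as above and a diffeomorphism $\psi:\partial\Omega_\rho\to\partial\Sigma_*$, with $\rho$ small, such that the metric of $\partial\Omega_\rho$ is joined to a metric conformal to $\psi^*\gamma_*$ by a path of metrics of positive scalar curvature.

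Then for every $\epsilon>0$ there is a smooth complete vacuum data set on $\Sigma\cong\Omega_\rho\cup_\psi\Sigma_*$, equal to that of $\Sigma_*$ outside a compact set, whose maximal globally hyperbolic development $M$ has the following properties.
\begin{enumerate}
\item $\Sigma$ is free of trapping. It meets the black hole region in a compact set diffeomorphic to $\Omega_\rho$, whose boundary has area less than $\epsilon$.
\item $J^+(\Sigma)$ contains a closed trapped surface diffeomorphic to $\partial\Sigma_*$.
\item There are a Cauchy hypersurface $\Sigma'\subset J^+(\Sigma)$, equal to $\Sigma$ outside a compact set, and a number $t_1$, such that the union of the exterior and the event horizon of $M$ in $J^+(\Sigma')$ is isometric to $(\cE\cup\cH)\cap J^+(\phi_{t_1}\Sigma_*)$.
\end{enumerate}
\end{theorem}

Here the exterior of $M$ is the chronological past of its copy of $\Mext\cap\{t\geq t_1\}$. The black hole region is the complement of the exterior.

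\begin{corollary}[Five dimensions]\label{CO:Five}
The conclusions of Theorem \ref{TH:Main} hold for every five-dimensional regular black hole all of whose horizon components have cross-section $S^3$ or $S^1\times S^2$.
\end{corollary}

The main step is the following local statement.

\begin{theorem}[Characteristic gluing to all orders]\label{TH:Glue}
Let $S$ be a seed in $(M_0,g_0)$, and let $\cH$ be a strictly stable non-degenerate Killing horizon in a vacuum spacetime $(M_*,g_*)$. Suppose that $\gamma^0$ has smaller area than $\gamma_*$. Suppose also that $S$ is identified with $N$ so that $(\gamma^0,\omega^0)$ and $(\gamma_*,\omega_*)$ are joined by a path in $\cP$.

After an isotopy of this identification, there is an affine parameter $\us\in[0,\ell_1]$ on the future incoming null hypersurface of $S$ with the following property. For every $\ell\in(0,\ell_1)$ there is a smooth vacuum metric on a future neighborhood of two null hypersurfaces $\cN=[s_0,\infty)\times N$ and $\uN=[0,\ell_1)\times N$ with a common corner, such that:
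\begin{enumerate}
\item away from the corner, it extends to a smooth vacuum metric on the past sides of $\cN$ and $\uN$;
\item on the past side of $\uN\cap\{\us\geq\ell\}$ the extension is $g_0$, and on the past side of $\cN\cap\{s\geq9\}$ it is $g_*$, where $\cN\cap\{s\geq9\}$ is identified with the part of $\cH$ after a cross-section;
\item $\thb<0$ on all sections of $\cN$ and $\uN$, $\theta>0$ on all sections of $\uN$, and the corner has at most twice the area of $S$.
\end{enumerate}
\end{theorem}

On both hypersurfaces $\theta$ denotes the outgoing expansion and $\thb$ the incoming one.

\section{The Preliminary Results}\label{S:Prelim}

\subsection{Comparison Lemmas}

\begin{lemma}[Comparison with an optical function]\label{LE:Compare}
Let $w$ be an optical function and $Z$ a spacelike submanifold of codimension two. At a critical point of $w|_Z$, the expansion of $Z$ along $-\nabla w$ equals $\theta_w+\Delta_Zw$.

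Let $W$ be a compact domain in a spacelike hypersurface. A local minimum of $w|_W$ at which $\theta_w>0$ is a point of $\partial W$ with positive outgoing expansion. A local maximum at which $\theta_w<0$ is a point of $\partial W$ with negative incoming expansion.
\end{lemma}

\begin{proof}
We have $\Delta_Zw=\tr_ZD^2w+g(\vec H,\nabla w)$, where $\vec H$ is the mean curvature vector. At a critical point $-\nabla w$ is normal to $Z$, and the last term is the corresponding expansion. Also $\tr_ZD^2w=\Box_gw$, because $D^2w(\nabla w,\cdot)=0$. This proves the formula. On a spacelike hypersurface $w$ has no critical points, so local extrema of $w|_W$ lie on $\partial W$. The normal $-\nabla w$ is outgoing at a minimum and incoming at a maximum.
\end{proof}

In a regular black hole, let $S_t$ be the sphere $\{|x|=R_0\}$ at time $t$. Define the advanced time
\[
T(P)=\sup\{t:\ S_t\cap J^-(P)\neq\emptyset\},\qquad P\in I^+(\Mext)\setminus\Mext .
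\]
It is non-decreasing along future causal curves, and $T\circ\phi_t=T+t$.

\begin{lemma}[Advanced time]\label{LE:T}
The function $T$ is finite and continuous. Near every point $P$ there is an optical function $w\leq T$ with $w(P)=T(P)$ and $\theta_w(P)<0$.
\end{lemma}

\begin{proof}
By global hyperbolicity, $T$ is finite and upper semicontinuous, and the supremum is attained. Put $t_0=T(P)$. Then $P\notin I^+(S_{t_0})$. So $P$ lies on a null geodesic normal to $S_{t_0}$ which has no focal point before $P$. This geodesic cannot meet $\{|x|=R_0\}$ again, so it is incoming.

Let $P'$ be a point on it shortly after $S_{t_0}$. Near $P'$ the incoming null hypersurfaces of the spheres $S_t$ are the level sets $\{w_0=t\}$ of an optical function $w_0\leq T$, with $\theta_{w_0}<0$. On a spacelike hypersurface through $P'$ put $w=w_0-\delta\operatorname{dist}(\cdot,P')^2$. Extend $w$ as an optical function, with $\nabla w=\nabla w_0$ at $P'$.

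This adds $2\delta$ times the identity to the null second fundamental form at $P'$. The index form of the segment from $P'$ to $P$, on fields vanishing at $P$, was nonnegative and now becomes positive definite. Hence there is no focal point up to and including $P$, and $w$ is smooth there. For small $\delta$ we have $\theta_w(P')<0$, so $\theta_w(P)<0$ by \eqref{EQ:Ray}. Since $w$ is constant along its characteristics, $w\leq T$. This also gives lower semicontinuity.
\end{proof}

\subsection{Positivity of the Horizon Data}

\begin{lemma}[Strict stability]\label{LE:Stable}
Every horizon component of a regular black hole is strictly stable.
\end{lemma}

\begin{proof}
The section $\{V=1\}$ has $\theta=0$ and $\thb=-\lambda$, by \eqref{EQ:L}. At a maximum of $T$ on this section, Lemmas \ref{LE:Compare} and \ref{LE:T} give a future null normal with negative expansion. Hence $\lambda>0$.
\end{proof}

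The first step of the next proof is the argument of \cite{GS}.

\begin{lemma}[Reduction to positive scalar curvature]\label{LE:PSC}
Let $(\gamma,\omega)\in\cP$, and let $\gamma'$ be a metric conformal to $\gamma$ with $R_{\gamma'}>0$. Then $(\gamma,\omega)$ is joined to $(\gamma',0)$ in $\cP$.
\end{lemma}

\begin{proof}
For $f\not\equiv0$,
\[
\int|df|^2+\tfrac12R_\gamma f^2>\int|df|^2+(\dv\omega+|\omega|^2)f^2=\int|df-f\omega|^2 .
\]
So the first eigenfunction $e^\varphi$ of $-\Delta+\frac12R_\gamma$ has positive eigenvalue. This says that $(\gamma,d\varphi)\in\cP$, and we join $\omega$ to $d\varphi$ linearly.

For $\tau\in[0,1]$ put $\gamma_\tau=e^{2\tau\varphi/(m-1)}\gamma$ and $\omega_\tau=(1-\tau)d\varphi$. The conformal transformation laws give
\[
e^{2\tau\varphi/(m-1)}Q(\gamma_\tau,\omega_\tau)=\tfrac12R_\gamma-\Delta\varphi-\Big[(1-\tau)^2+\tfrac{m-2}{m-1}\big(\tau-\tfrac{\tau^2}2\big)\Big]|d\varphi|^2 .
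\]
The bracket is at most $1$, so this path stays in $\cP$. Finally, $\gamma_1$ is joined to $\gamma'$, since the set of $f>0$ for which $f^{4/(m-2)}\gamma$ has positive scalar curvature is convex.
\end{proof}

\subsection{Shear Pulses}

Fix a metric $\hg_0$. The bundle of trace-free symmetric endomorphisms has rank $\frac12m(m+1)-1$, which exceeds $m$ because $m\geq3$. It therefore has a section $E$ with $\tr E^2=1$.

For a function $f(s,x)$, the metric $\hg=\hg_0e^{2fE}$ has the volume form of $\hg_0$, and
\begin{equation}\label{EQ:pulse}
\sigma=f_sE,\qquad|\sigma|^2=f_s^2,\qquad\dv_{\hg}\sigma=\dv_{\hg_0}(f_sE)-f_s\,df .
\end{equation}
To check the last formula, let $\nabla$ be the connection of $\hg_0$. The volume forms agree, so $\dv_{\hg}\sigma=\dv_{\hg_0}\sigma-\frac12\tr(\sigma\hg^{-1}\nabla\hg)$. Since $E$ commutes with its exponentials, $\tr(Ee^{-2fE}\nabla e^{2fE})=\tr(E\,\nabla(2fE))=2\,df$.

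Let $J$ be a bounded open interval. For $f\in C_c^\infty(J\times N)$ we consider two one-forms:
\[
\text{(a)}\quad\mathcal J(f)=-\int_J\dv_{\hg}\sigma\,ds,\qquad\qquad
\text{(b)}\quad\mathcal J(f)=\int_J\mu\Big(d\big(|\sigma|^2/\theta\big)-\dv_{\hg}\sigma\Big)ds .
\]
In (b), $\mu>0$ is a given function of $s$ alone, with $\theta=\mu'/\mu>0$. Thus (b) is the change of $p$ in \eqref{EQ:p}.

\begin{lemma}[Exact control]\label{LE:Pulse}
In each case there is $c_0>0$ with the following property. For $c>0$ and every one-form $\eta$ with $|\eta|\leq c_0c^2$, there is $f[c,\eta]$, supported in a fixed compact subset of $J\times N$, with
\[
\mathcal J(f[c,\eta])=\eta .
\]
The value $f[c,\eta](s,x)$ is a smooth function of $(s,x,\eta(x))$, and $f[c,0]=c\,f[1,0]$.
\end{lemma}

\begin{proof}
Consider case (b). Take $\alpha(s)$ and $\beta(s)$ compactly supported in a given subinterval, with $\int\mu\alpha'=\int\mu\beta'=0$. Let $f=\alpha A+\beta B$, where $A$ and $B$ are functions on $N$. The term $\dv_{\hg_0}(f_sE)$ in \eqref{EQ:pulse} integrates to zero, so
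\[
\mathcal J(f)=I(\alpha,\alpha)A\,dA+I(\beta,\beta)B\,dB+I(\alpha,\beta)A\,dB+I(\beta,\alpha)B\,dA ,
\]
where $I(\alpha,\beta)=\int\mu(2\theta^{-1}\alpha'\beta'+\alpha'\beta)\,ds$. Integration by parts gives
\[
I(\alpha,\alpha)=\tfrac12\int\mu\theta^{-1}(2\alpha'+\theta\alpha)^2,\qquad I(\alpha,\beta)-I(\beta,\alpha)=\int\mu(2\alpha'+\theta\alpha)\beta .
\]
The first expression is positive for $\alpha\neq0$. The condition on $\beta$ reads $\int\mu\theta\beta=0$, and the compactly supported function $2\alpha'+\theta\alpha$ is not a multiple of $\theta$. So we can choose $\beta$ to make the second expression nonzero. After orthonormalizing for the symmetric part of $I$, we have
\[
I(\alpha,\alpha)=I(\beta,\beta)=1,\qquad I(\alpha,\beta)=-I(\beta,\alpha)=\nu\neq0 .
\]
For functions $a$ and $\varphi$ on $N$, put $A=a\cos(\varphi/\nu)$ and $B=a\sin(\varphi/\nu)$. Then
\[
\mathcal J(f)=\tfrac12d(a^2)+a^2d\varphi .
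\]
In case (a) the form is $I(\alpha,\beta)=\int\alpha'\beta$, which is antisymmetric. The same choice of $A$ and $B$ gives $\mathcal J(f)=a^2d\varphi$.

Let $(\varphi_1,\dots,\varphi_q)$ embed $N$ in $\R^q$. Then $\eta=\sum\eta_i\,d\varphi_i$, with $\eta_i(x)$ smooth in $x$ and linear in $\eta(x)$. On $2q$ disjoint subintervals use the pulses with $\varphi=\pm\varphi_i$ and $a=(c^2\pm\frac12\eta_i)^{1/2}$. The terms $d(a^2)$ cancel in pairs, and the remaining terms add up to $\eta$.
\end{proof}

Let $\cP_0\subset\cP$ consist of the pairs with a given volume form. A smooth path in $\cP_0$ is \emph{horizontal} if it is constant near its ends and satisfies $\partial_s\omega=-\dv_\gamma\sigma$.

\begin{lemma}[Horizontal paths]\label{LE:Hor}
Two pairs which are joined by a path in $\cP_0$ are joined by a horizontal path.
\end{lemma}

\begin{proof}
Horizontal paths can be reparametrized, reversed and concatenated. They thus define an equivalence relation, and it suffices to show that its classes are open.

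Fix $(\gamma,\omega)$, and apply Lemma \ref{LE:Pulse} in case (a) with $\hg_0=\gamma$. For a small fixed $c$, the horizontal path defined by $f[c,0]$ stays in $\cP_0$. The same then holds for $f[c,\eta]$ when $\eta$ is small. So $(\gamma,\omega)$ is equivalent to $(\gamma,\omega+\eta)$ for all small $\eta$.

A nearby pair in $\cP_0$ has the form $(\gamma e^X,\omega')$, with $X$ small and trace-free. Let $\zeta(s)$ increase from $0$ to $1$ and be constant near the ends. Along $\gamma e^{\zeta X}$, solve $\partial_s\omega=-\dv\sigma$ backwards from $\omega'$. This path stays in $\cP_0$ and starts at $(\gamma,\omega+\eta)$ with $\eta$ small.
\end{proof}

\section{A Fixed Point Lemma for Taylor Series}\label{S:Fixed}

Fix a Euclidean vector bundle with metric connection over $N$. Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ and $\|b\|_k=\|\Lambda^kb\|_{L^2}$ for $k\in\mathbb Z$. Fix $\ell\in(0,1]$. Let $\mathcal X$ be the Fr\'echet space of smooth families $h(s)$ of sections, $s\geq0$, with $h(0)=0$ and $h(s)=0$ for $s\geq\ell/2$. We set
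\[
|h|_k=\Big(\int_0^\ell\|\partial_sh\|_k^2\,ds\Big)^{1/2},\qquad\cU=\{h\in\mathcal X:\ |h|_{k_0}\leq\varepsilon\},
\]
for given $k_0\geq0$ and $\varepsilon>0$. Note that $\sup_s\|h(s)\|_k\leq|h|_k$.

\begin{definition}[Finite loss]
A map $\mathcal F$ from $\cU$ to smooth sections has \emph{finite loss} if it is continuous for the $C^\infty$ topologies and there is an integer $d$ such that, for all $k\geq0$ and all $B$, the norm $\|\mathcal Fh\|_k$ is bounded on $\{h\in\cU:|h|_{k+d}\leq B\}$.
\end{definition}

\begin{lemma}[Self-consistent Taylor series]\label{LE:Fix}
Let $\mathcal F_1,\mathcal F_2,\dots$ have finite loss. Then there is $h\in\cU$ with $\partial_s^jh(0)=\mathcal F_jh$ for all $j\geq1$.
\end{lemma}

The maps $\mathcal F_j$ need not be small, and their losses may grow arbitrarily fast with $j$.

\begin{proof}
Let $d_j$ be a loss for $\mathcal F_j$. We may assume that $d_j\geq k_0+j$. Take $\zeta\in C_c^\infty([0,\ell/2))$ equal to $1$ near $0$. For $\delta_j\in(0,1]$, define by the spectral theorem
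\[
(\mathcal B_jb)(s)=\frac{s^j}{j!}\,\zeta\big(s\Lambda^{2d_j+2}/\delta_j\big)\,b .
\]
This is a continuous linear map from smooth sections to $\mathcal X$. The $j$th derivative of $\mathcal B_jb$ at $s=0$ is $b$, and all other derivatives vanish there. Rescaling $s$ on each eigenspace of $\Lambda$ gives
\begin{equation}\label{EQ:Borel}
|\mathcal B_jb|_k\leq C_j\delta_j^{1/2}\|b\|_{k-d_j-1},\qquad
\sup_s\|\partial_s^i\mathcal B_jb\|_k\leq C_j\delta_j\|b\|_k\quad(i<j),
\end{equation}
with $C_j$ independent of $k$ and $\delta_j$.

We first define a convex set which does not depend on the $\delta_j$. Put $B_{k_0}=\varepsilon$, and for $k>k_0$ put
\[
B_k=\varepsilon+\sum_{j:\ d_j<k}C_j\sup\big\{\|\mathcal F_jh\|_{k-d_j-1}:\ h\in\cU,\ |h|_{k-1}\leq B_{k-1}\big\}.
\]
The sum has finitely many terms, and each is finite by the finite loss property. The set
\[
\mathcal C=\{h\in\mathcal X:\ |h|_k\leq B_k\text{ for all }k\geq k_0\}\subset\cU
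\]
is nonempty, closed and convex. Each $\mathcal F_j(\mathcal C)$ is bounded in every Sobolev norm. By \eqref{EQ:Borel} we can now choose $\delta_j$ so that, for all $h\in\mathcal C$,
\begin{equation}\label{EQ:Choice}
|\mathcal B_j\mathcal F_jh|_{d_j}\leq2^{-j}\varepsilon,\qquad\sup_s\|\partial_s^i\mathcal B_j\mathcal F_jh\|_j\leq2^{-j}\quad(i<j).
\end{equation}

By the second bound, $\mathcal Gh=\sum_j\mathcal B_j\mathcal F_jh$ converges in $\mathcal X$, uniformly on $\mathcal C$. So $\mathcal G$ is continuous, and $\mathcal G(\mathcal C)$ is bounded in $C^\infty$, hence relatively compact. Let $k\geq k_0$. The terms with $d_j\geq k$ contribute at most $\varepsilon$ to $|\mathcal Gh|_k$, by \eqref{EQ:Choice}. The others contribute at most $B_k-\varepsilon$, by \eqref{EQ:Borel}. Thus $\mathcal G(\mathcal C)\subset\mathcal C$. The Schauder--Tychonoff theorem gives a fixed point, and it has the required Taylor series.
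\end{proof}

\section{Construction of the Characteristic Data}\label{S:Gluing}

In this section we prove Theorem \ref{TH:Glue}. The outgoing hypersurface is divided as follows.
\begin{center}
\begin{tabular}{ll}
$[s_0,1]$ & free data near the corner\\
$[1,2]$ and $[3,4]$ & shear-free interpolation\\
$[2,3]$ & pulses which correct $\omega$ exactly\\
$[4,5]$ & a small pulse which removes almost all of the expansion\\
$[5,8]$ & deformation to $(\gamma_*,\omega_*)$, with large $\kappa$\\
$[8,\infty)$ & the Killing horizon
\end{tabular}
\end{center}

\subsection{The Reference Data}

Take a smooth path in $\cP$ from $(\gamma^0,\omega^0)$ to $(\gamma_*,\omega_*)$. Rescale its metrics by constants so that they all have the area of $\gamma_*$. By Moser's theorem, we can pull the path back by an isotopy ending at the identity so that all volume forms equal that of $\gamma_*$. This changes the identification of $S$ with $N$ by an isotopy. From now on $\cP_0$ and all metrics $\hg$ refer to this volume form. We have $\gamma^0=r_0^2\hg_0$ with a constant $r_0<1$, and $(\hg_0,\omega^0)$ is joined to $(\gamma_*,\omega_*)$ in $\cP_0$.

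Let $\alpha\in C_c^\infty(4,5)$ be nonzero and small in $C^1$. For $s\leq5$ put $\hg^\circ=\hg_0e^{2\alpha(s)E}$ and $\kappa=0$. Let $r^\circ(s)$ be the solution of \eqref{EQ:r} which equals $1$ near $s=5$. For $s\leq4$ it is affine, with a small positive slope. So there is $s_0<0$ with $r^\circ(s_0)=r_0$.

We normalize $L$ on $S$ so that $\theta$ equals the constant $m\,\partial_sr^\circ(s_0)/r_0$. Then $\omega=\omega^0$ on $S$. This also fixes $\Lb$, and with it the affine parameter $\us$. Choose $\ell_1\leq1$ so that the incoming null hypersurface of $S$ is embedded, with $\theta>0>\thb$, for $0\leq\us\leq\ell_1$.

Let $\omega^\circ$ solve \eqref{EQ:mom} with $\omega^\circ(s_0)=\omega^0$. On $[s_0,5]$,
\[
\omega^\circ=(r_0/r^\circ)^m\omega^0+O(\|\alpha\|_{C^1})
\]
in every $C^k(N)$. Both $(\hg_0,0)$ and $(\hg_0,\omega^0)$ lie in $\cP$, and so does the segment between them. Hence $(\hg^\circ,\omega^\circ)\in\cP_0$ on $[s_0,5]$ if $\alpha$ is small enough. We fix such an $\alpha$.

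By convexity, $(\hg_0,\omega^\circ(5))$ is joined to $(\hg_0,\omega^0)$ in $\cP_0$. Using Lemma \ref{LE:Hor}, we continue $(\hg^\circ,\omega^\circ)$ so that it is constant on $[5,6]$, horizontal on $[6,7]$, and equal to $(\gamma_*,\omega_*)$ for $s\geq7$. We put $r^\circ=1$ for $s\geq5$. This continuation does not satisfy \eqref{EQ:r}, which we correct next.

\subsection{The Data near the Killing Horizon}

Fix $\zeta_0\in C_c^\infty(5,8)$ with $\zeta_0\geq0$ and $\zeta_0=1$ on $[6,7]$. On $[3,\infty)$ take $\hg=\hg^\circ$ and $\kappa=K\zeta_0(s)$. Let $r_K$ and $\omega_K$ solve \eqref{EQ:r} and \eqref{EQ:mom}, with $r_K=1$ and $\omega_K=\omega_*$ for $s\geq7$.

\begin{lemma}[Slow deformation]\label{LE:Tail}
As $K\to\infty$, $(r_K,\partial_sr_K,\omega_K)\to(r^\circ,\partial_sr^\circ,\omega^\circ)$ in every $C^k(N)$, uniformly for $s\geq3$.
\end{lemma}

\begin{proof}
For $5\leq s\leq7$,
\[
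\partial_sr_K(s)=\frac1m\int_s^7\exp\Big(-\int_s^{s'}\kappa\Big)\,|\sigma|^2r_K\,ds' .
\]
The integrand is supported where $\kappa=K$, and there the exponential has integral at most $1/K$. Hence
\[
\|\partial_sr_K\|_{C^k}\leq C_kK^{-1}\sup_{[5,7]}\|r_K\|_{C^k}.
\]
It follows that $r_K-1$ and $\partial_sr_K$ are $O(1/K)$ in $C^k$ on $[5,7]$. On $[3,5]$ equation \eqref{EQ:r} does not involve $K$, and its data at $s=5$ converge. Finally $d\kappa=0$, so \eqref{EQ:mom} converges to the equation satisfied by $\omega^\circ$.
\end{proof}

\subsection{The Data on the Incoming Hypersurface}

Fix $\ell\in(0,\ell_1)$. We use Section \ref{S:Fixed} for pairs $(h,\uh)\in\cU$ of symmetric two-tensors, with $k_0$ large and $\varepsilon$ small.

For quantities which depend on the null parameter, finite loss will refer to the supremum of the norm in that parameter. For $\chi$ and $\sigma$ it will refer to the $L^2$ norm. Finite loss is preserved by angular differentiation, by products, and by composition with smooth functions on compact sets. It is also preserved by solving a linear ordinary differential equation whose coefficients and source have finite loss in $L^1$. To see this, differentiate the equation in the angles and use Gr\"onwall's inequality. This applies to \eqref{EQ:r}, which is quadratic in $\sigma$, and to \eqref{EQ:mom} and \eqref{EQ:b}, which have degree at most one in $\chi$.

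Let $\ug^0(\us)$ be the metric on the incoming null hypersurface of $S$ in $M_0$. On $\uN$ we prescribe $\kappa=0$ and the conformal class of $\ug^0+\uh$. We solve \eqref{EQ:r}, \eqref{EQ:mom} and \eqref{EQ:b} backwards, with the values of $M_0$ for $\us\geq\ell/2$. This gives a null data set with metric $\ug$, together with transversal derivatives $\ub_j$.

Since $\uh(0)=0$, we have $\ug(0)=\Phi^2\gamma^0$ for a function $\Phi$. We also obtain values $\theta^c$, $\thb^c$ and $\omega^c$ at the corner. Here $\theta^c=\frac12\tr\ub_1(0)$, and $-\omega^c$ is the one-form of the incoming data.

All these quantities have finite loss. We apply the same estimates to their differences from the values at $\uh=0$. For $k_0$ large, the metric, the one-form and both expansions on $\uN$ are then within $O(\varepsilon)$ of those of $M_0$ in $C^{10}(N)$. For small $\varepsilon$ this gives the assertions about $\uN$ and the corner in part 3 of the theorem.

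\subsection{The Data on the Outgoing Hypersurface}

On $[s_0,2]$ prescribe $\kappa=0$ and the conformal class of $\gamma^0+h(s-s_0)$. Solve \eqref{EQ:r} and \eqref{EQ:mom} forwards from
\[
(\gamma,\theta,\omega)(s_0)=(\Phi^2\gamma^0,\theta^c,\omega^c).
\]
We call the solution $r_h$, $\omega_h$. The metric, $\partial_sr_h$ and $\omega_h$ are within $O(\varepsilon)$ of the reference values in $C^8(N)$.

These data are shear-free on $[1,2]$, so by \eqref{EQ:p} their one-form $p$ has a constant value $p_h$ there. In the same way, the data of Lemma \ref{LE:Tail} have a constant value $p_K$ on $[3,4]$. Both values tend to $r_0^m\omega^0$ as $\varepsilon\to0$ and $K\to\infty$.

Let $\zeta_1(s)$ equal $1$ near $s=1$ and $0$ for $s\geq2$. Let $\zeta_2(s)$ equal $0$ for $s\leq3$ and $1$ near $s=4$. Apply Lemma \ref{LE:Pulse} in case (b), with $J=(2,3)$ and $\mu=(r^\circ)^m$. On $[1,4]$ define
\begin{equation}\label{EQ:Middle}
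r=r^\circ+\zeta_1(r_h-r^\circ)+\zeta_2(r_K-r^\circ),\qquad\hg=\hg_0e^{2fE},\qquad f=f[c,\,p_K-p_h].
\end{equation}
For small $\varepsilon$ and large $K$ we have $\theta>0$. We define $\kappa$ by \eqref{EQ:Ray}, and $\omega$ by \eqref{EQ:p} with $p(1)=p_h$. Then $p$ is constant on $[1,2]$ and on $[3,4]$, and it changes by exactly $p_K-p_h$ on $[2,3]$. So \eqref{EQ:Middle} agrees with the data $r_h,\omega_h$ near $s=1$, and with the data $r_K,\omega_K$ near $s=4$. We obtain a smooth null data set on $[s_0,\infty)$, equal to $(\gamma_*,0,\omega_*)$ for $s\geq8$.

The constants are chosen in the following order. First fix $c$ so small that the data on $[1,4]$ given by $r^\circ$, $f[c,0]$ and $p(1)=r_0^m\omega^0$ stay in $\cP$. Then fix $K$ large and $\varepsilon$ small. By continuity and Lemma \ref{LE:Tail}, $Q(\gamma,\omega)>0$ along the whole of $\cN$, for all $(h,\uh)\in\cU$. The functions $r$, the expansion $\theta$ on $[1,4]$, and the amplitudes in Lemma \ref{LE:Pulse} are bounded below uniformly on $\cU$. Hence $\gamma$, $\chi$, $\kappa$ and $\omega$ have finite loss.

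Solve \eqref{EQ:Cross} forwards from $\thb(s_0)=\thb^c<0$. Since $Q>0$, we get $\thb<0$ everywhere. Moreover $-\thb(8)$ lies between two positive constants, uniformly on $\cU$. The zeroth-order coefficient of $\cL$ is $\lambda>0$, so the equation
\begin{equation}\label{EQ:Cut}
\cL V_0=-\thb(8)
\end{equation}
has a unique solution. By the maximum principle, $V_0$ also lies between two positive constants. By elliptic regularity it has finite loss.

We identify $\{s\geq8\}$ with a part of $\cH$ by $V=V_0+s-8$. On it let $b_j$ be the transversal derivatives of $g_*$. They are smooth functions of the two-jet of $V_0$, because Gaussian null coordinates are built from the section and its normal by the exponential map. Extend the $b_j$ to $[s_0,8]$ by solving \eqref{EQ:b} backwards. Then $b_j(s_0)$ has finite loss. By \eqref{EQ:L} and \eqref{EQ:Cut}, $\frac12\tr b_1=\thb$ at $s=8$. Both sides solve \eqref{EQ:Cross}, so they agree for all $s$. In particular,
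\begin{equation}\label{EQ:Trace}
\tfrac12\tr b_1(s_0)=\thb^c .
\end{equation}

\subsection{Proof of Theorem \ref{TH:Glue}}

By Lemma \ref{LE:Fix}, there is $(h,\uh)\in\cU$ such that, for all $j\geq1$,
\begin{equation}\label{EQ:Match}
\partial_s^jh(0)=\Phi^{-2}\ub_j(0),\qquad\partial_{\us}^j(\ug^0+\uh)(0)=\Phi^{-2}b_j(s_0).
\end{equation}
We fix this pair and extend both null data sets slightly beyond the corner.

\emph{The past sides.} Apply Theorem \ref{TH:CIVP} backwards from the section $s=9$. We use our data on $\cN$, and the data of $M_*$ on the transversal null hypersurface. This gives a vacuum metric on the past side of $\cN\cap\{s\leq9\}$. It agrees with $g_*$ near $s=9$ by uniqueness, and we continue it by $g_*$ for $s\geq9$. By Lemma \ref{LE:Transport}, its transversal derivatives are the $b_j$. Starting from $\us=\ell$, we get in the same way a vacuum metric on the past side of $\uN$. It equals $g_0$ for $\us\geq\ell$, and its transversal derivatives are the $\ub_j$.

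\emph{The corner.} Consider the series
\[
\Phi^2\gamma^0+\sum_{j\geq1}b_j(s_0)\frac{y^j}{j!}.
\]
It is the Taylor series of the metric on an affinely parametrized null hypersurface in the first of these solutions. It therefore satisfies \eqref{EQ:r} with $\kappa=0$. So does the Taylor series of $\ug$ at $\us=0$. By \eqref{EQ:Match} the two series are conformal. They have the same initial value and, by \eqref{EQ:Trace}, the same initial expansion. Equation \eqref{EQ:r} then forces them to be equal. The same argument applies with the hypersurfaces exchanged, using the definition of $\theta^c$. Thus
\begin{equation}\label{EQ:Jets}
\partial_{\us}^j\ug(0)=b_j(s_0),\qquad\partial_s^j\gamma(s_0)=\ub_j(0),\qquad j\geq1 .
\end{equation}

\emph{The future side.} Apply Theorem \ref{TH:CIVP} forwards to the data on $\cN\cup\uN$. The transversal derivatives of this solution satisfy \eqref{EQ:b}. By \eqref{EQ:Jets} they have the same values at the corner as $b_j$ and $\ub_j$, so they equal $b_j$ and $\ub_j$ everywhere. By Lemma \ref{LE:Transport}, the solutions on the two sides of each hypersurface have the same Taylor series in Gaussian null coordinates. They therefore join smoothly. This proves parts 1 and 2, and part 3 was obtained above. \qed

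\section{The Formation of Black Rings}\label{S:Formation}

We now prove Theorem \ref{TH:Main}.

\subsection{The Initial Hypersurface}

\begin{lemma}[Spacelike steps]\label{LE:Step}
Let $u$ be an optical function. Let $A_0$ and $A_1$ be spacelike hypersurfaces which meet $\{u=0\}$ in compact cross-sections, the second strictly later than the first. Near the part of $\{u=0\}$ between them there is a function $\tau$, with past-directed timelike gradient, such that $A_i=\{\tau=i\}$. For every smooth non-increasing function $\Gamma$, the gradient of $\tau-\Gamma(u)$ is past-directed and timelike.
\end{lemma}

\begin{proof}
Choose $\tau_0$ with positive derivative along the generators, such that $\tau_0-i$ is a defining function of $A_i$. Its gradient is timelike near the two cross-sections. Let $\beta\geq0$ vanish near them and be positive at all points of $\{u=0\}$ where $\nabla\tau_0$ is not timelike. Put $\tau=\tau_0+B\beta u$. On $\{u=0\}$,
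\[
g(\nabla\tau,\nabla\tau)=g(\nabla\tau_0,\nabla\tau_0)+2B\beta\,g(\nabla\tau_0,\nabla u),
\]
and $g(\nabla\tau_0,\nabla u)<0$. So a large constant $B$ suffices. The last assertion holds because $-\Gamma'(u)\nabla u$ is past-directed null or zero.
\end{proof}

For small $\delta>0$, the \emph{box} $\{|u|\leq\delta,\ 0\leq\tau\leq1\}$ is the product of a rectangle and a cross-section. We fix non-increasing functions $\Gamma_\pm$ which fall from $1$ to $0$. The derivative of $\Gamma_-$ is supported in $(-\delta,0)$, and that of $\Gamma_+$ in $(0,\delta)$.

The hypothesis of Theorem \ref{TH:Main} persists as $\rho$ decreases. By Lemma \ref{LE:Tube} we may assume that the components of $\partial\Omega_\rho$ are seeds. We may also assume that their total area is less than $\epsilon/4$ and less than the area of each horizon component. The pair $(\gamma^0,\omega^0)$ of a seed is joined to $(\gamma^0,0)$ by convexity. So the hypothesis, with Lemmas \ref{LE:Stable} and \ref{LE:PSC}, allows us to apply Theorem \ref{TH:Glue} to each component. The following construction is carried out for each of them.

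Choose a hyperplane $\Pi=\{x^0=\text{const}>0\}$ which cuts the incoming null hypersurface of the seed within $\{\us<\ell_1\}$. Choose $\ell$ so that $\us>3\ell$ on this cut. In the spacetime of Theorem \ref{TH:Glue}, let $u$ and $v$ be the optical functions with
\[
u=0,\quad v=s-s_0\quad\text{on }\cN,\qquad\qquad v=0,\quad u=\us\quad\text{on }\uN .
\]
Away from the corner we extend them, as optical functions, slightly to the past sides. By part 3 of Theorem \ref{TH:Glue},
\begin{equation}\label{EQ:Signs}
\theta_v<0\ \text{ near }\cN\cup\uN,\qquad\qquad\theta_u>0\ \text{ near }\uN .
\end{equation}
Let $A=\{u+v=\delta_0\}$, extended slightly across $\cN$ and $\uN$. We take $\delta_0<\ell/2$ so small that \eqref{EQ:Signs} holds on $A$, and that $A\cap\cN$ has at most twice the area of the corner.

On $\cN\cap\{s\geq9\}\subset\cH$ the advanced time $T$ is defined. Its minimum over a section tends to infinity with $s$. Indeed, late sections lie after $\phi_t\partial\Sigma_*$ for any given $t$, and $T\circ\phi_t=T+t$. Put $v_1=10-s_0$. We can then choose $v_2>v_1$ and a function $\Xi$ with $\Xi'>0$ such that
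\begin{equation}\label{EQ:Xi}
T<\Xi(v)\ \text{ on }\cN\cap\{v=v_1\},\qquad\qquad T>\Xi(v)\ \text{ on }\cN\cap\{v=v_2\}.
\end{equation}
Choose $t_1$ so large that $\phi_{t_1}\partial\Sigma_*$ lies in $\{v>v_2\}$ on every component.

Apply Lemma \ref{LE:Step} along $\cN$ to $A$ and $\phi_{t_1}\Sigma_*$, and along $\uN$ to $A$ and $\Pi$. In each case the later hypersurface is extended smoothly to the future side. We obtain functions $\tau$ and $\underline\tau$. Take $\delta$ so small that the boxes are disjoint and that \eqref{EQ:Signs} and \eqref{EQ:Xi} persist in them. We also require $u>2\ell$ on the part of $\Pi$ in the box, and $u<\ell$ on $A$. From the inside out, $\Sigma$ consists of:
\begin{enumerate}
\item the \emph{core}, which is the compact tube in $\Pi$ bounded by $\{v=-\delta\}$;
\item the step $\{\underline\tau=\Gamma_-(v)\}$ in the box along $\uN$;
\item the part of $A$ between the two boxes;
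\item the step $\{\tau=\Gamma_-(u)\}$ in the box along $\cN$;
\item the part of $\phi_{t_1}\Sigma_*$ outside the boxes.
\end{enumerate}
These pieces join smoothly and are spacelike, and each lies in a vacuum spacetime. So $\Sigma$ carries smooth complete vacuum data. Pieces 2--4 form a collar, and hence $\Sigma\cong\Omega_\rho\cup_\psi\Sigma_*$.

Let $\Sigma_{\rm in}\cong\Omega_\rho$ be the compact part of $\Sigma$ bounded by the surfaces $A\cap\cN$. Its boundary has area less than $\epsilon$.

\subsection{The Development}

Let $M$ be the maximal globally hyperbolic development of $\Sigma$. We use the standard fact that every Cauchy development of an open subset of a Cauchy hypersurface embeds in $M$.

Define $\Sigma'$ by replacing $\Gamma_-$ with $\Gamma_+$ in piece 4. Let $\mathcal K$ be the closure of $\{\Gamma_-(u)<\tau<\Gamma_+(u)\}$. It is compact. Both functions $\tau-\Gamma_\pm(u)$ decrease strictly along past-directed causal curves. Such a curve starting in $\mathcal K$ therefore stays in $\mathcal K$ until it meets $\Sigma$. So a neighborhood of $\mathcal K$ embeds in $M$. A future causal curve can enter $\mathcal K$ only through $\Sigma$, and it must leave through $\Sigma'$. Hence $\Sigma'$ is a Cauchy hypersurface.

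The hypersurface $\Sigma'$ contains all of $\phi_{t_1}\Sigma_*$. By Definition \ref{DE:BH}, the future Cauchy development of the interior of $\phi_{t_1}\Sigma_*$ in $M_*$ is $\cE^+=\cE\cap J^+(\phi_{t_1}\Sigma_*)$. So $\cE^+$ embeds in $M$. Every point of $\cE^+$ is in the past of $\Mext\cap\{t\geq t_1\}$. Conversely, a past-directed causal curve from $\cE^+$ stays in $\cE^+$ until it meets $\Sigma'$. Thus $\cE^+$ is exactly the exterior of $M$ in $J^+(\Sigma')$.

For any $t_2>t_1$ we can repeat the argument for $\mathcal K$, with a step from $\Sigma'$ to $\phi_{t_2}\Sigma_*$. So $M$ contains a neighborhood of every point of $\cN$ after $A$, and the isometry extends to the horizon. This proves part 3 of Theorem \ref{TH:Main}.

A point of piece 4 with $u<0$ is joined to the interior of $\phi_{t_1}\Sigma_*$ by a generator of a level set of $u$. It therefore lies in the exterior. On the other hand, $u$ does not decrease along future causal curves in $\mathcal K$. So no such curve from $\Sigma_{\rm in}$ reaches $\cE^+$. Hence the black hole region meets $\Sigma$ exactly in $\Sigma_{\rm in}$.

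For part 2, take a late section of $\cN$, where $\theta=0$ and $\thb<0$. Let $f>0$ satisfy $\cL^*f=\lambda f$. Move the section along the null geodesics tangent to $f\Lb$. The resulting null hypersurface has one-form $-\omega_*+d\log f$. By \eqref{EQ:Cross}, with the roles of the two normals exchanged, the initial derivative of the outgoing expansion is
\[
-Q(\gamma_*,-\omega_*+d\log f)=-f^{-1}\cL^*f=-\lambda<0 .
\]
The nearby sections are therefore trapped.

\subsection{Absence of Trapping}

Let $W\subset\Sigma$ be a compact domain, which we may take to be connected. Suppose first that $W$ meets $\{|x|\geq R_0\}$. At a maximum of $|x|$ on $W$, the boundary touches a coordinate sphere from the inside, so its mean curvature is at least that of the sphere. Both required inequalities follow. From now on $W$ avoids this region.

\emph{The outgoing expansion.} Suppose that $W\not\subset\Sigma_{\rm in}$. In $M$ put
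\[
U(P)=\inf\{t\geq t_1:\ S_t\cap J^+(P)\neq\emptyset\}.
\]
This function is lower semicontinuous, and it is finite at some point of $W$. It is larger than $t_1$ on $W$, because $\Sigma$ is acausal. At a minimum of $U|_W$, the time reverse of the proof of Lemma \ref{LE:T} gives an optical function $w\geq U$, with equality and with $\theta_w>0$ at that point. Lemma \ref{LE:Compare} applies.

Suppose next that $W\subset\Sigma_{\rm in}$. Let $\hat u=\min(u,2\ell)$ on pieces 2--4 and $\hat u=2\ell$ on the core. This is a continuous function on $\Sigma_{\rm in}$. If $\min_W\hat u<2\ell$, then $u|_W$ has a local minimum, and we use \eqref{EQ:Signs} and Lemma \ref{LE:Compare}. Otherwise $W$ lies in Minkowski space. We then use the optical function $x^0-|x-x_0|$, with $x_0$ far away.

\emph{The incoming expansion.} Extend $v$ by the constant $-\delta$ to each core. On $\Sigma\setminus\{|x|\geq R_0\}$ define
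\[
\Psi=\begin{cases}
\Xi(v)&\text{where }v\leq v_1,\\
\max(\Xi(v),T)&\text{where }v_1\leq v\leq v_2,\\
T&\text{elsewhere.}
\end{cases}
\]
It is continuous by \eqref{EQ:Xi}. Let $P$ be a maximum of $\Psi|_W$. If $P$ is not in a core, then $v|_W$ or $T|_W$ has a local maximum at $P$. We conclude by Lemma \ref{LE:Compare}, together with \eqref{EQ:Signs} or Lemma \ref{LE:T}. If $P$ is in a core, then $W$ lies in that core, since $W$ is connected and $\Psi$ is larger just outside it. We then use the optical function $x^0+|x-x_0|$.

So $\Sigma$ is free of trapping, and Theorem \ref{TH:Main} is proved. \qed

\subsection{Proof of Corollary \ref{CO:Five} and Theorem \ref{TH:Intro}}

Let $C\subset\R^4$ consist of a point for each component $S^3$ and a circle for each component $S^1\times S^2$. The first part of the proof of Lemma \ref{LE:PSC}, with Lemma \ref{LE:Stable}, shows that $\gamma_*$ is conformal to a metric of positive scalar curvature.

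Marques \cite{Mar} proved that, on a closed orientable three-manifold, the space of such metrics modulo diffeomorphisms is path-connected if it is nonempty. The space itself is locally path-connected, so diffeomorphisms act transitively on its path components. This gives the map $\psi$ required in Theorem \ref{TH:Main}, and proves Corollary \ref{CO:Five}.

An Emparan--Reall ring is a regular black hole, by Section \ref{SS:BH}, and $\Sigma_*$ is the complement in $\R^4$ of an open tube around a circle. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{LP}. Hence $\Omega_\rho\cup_\psi\Sigma_*\cong\R^4$ for every $\psi$, and Theorem \ref{TH:Intro} follows. \qed

\end{document}
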